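\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\H}{\mathbb H}
\newcommand{\II}{\mathrm{II}}
\newcommand{\dd}{\mathrm d}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{Negatively curved Einstein metrics on covers\\ with a crossing branch locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct compact Einstein manifolds of negative sectional curvature as covers of hyperbolic manifolds, branched along two totally geodesic submanifolds which cross. The constructions of Fine--Premoselli and Hamenst\"adt--J\"ackel need a smooth branch locus, because they start from an explicit model metric. We produce a model for the crossing whenever the dimension is large compared with the ramification indices. It is a perturbation of an explicit spacelike hypersurface in a Lorentzian product. The perturbation uses an inverse function theorem whose constants do not depend on the dimension.
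\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Einstein metrics on branched covers}

Gromov and Thurston \cite{GT} showed that a cover of a compact hyperbolic manifold, branched along a totally geodesic submanifold of codimension two, carries a metric of negative curvature. Whether it also carries an Einstein metric is understood only in special cases. The results closest to ours are the following.

\begin{enumerate}
\item \textbf{Dimension four.} Fine and Premoselli \cite{FP} found negatively curved Einstein metrics on branched covers of deep congruence manifolds.
\item \textbf{All dimensions.} Hamenst\"adt and J\"ackel \cite{HJ} found examples for every $n\geq4$. They use subgroup separability to make the gluing error small in $L^2$.
\item \textbf{The K\"ahler case.} Guenancia and Hamenst\"adt \cite{GH} proved the analogue for branched covers of ball quotients.
\end{enumerate}

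In each case the branch locus is smooth. The metric near it is then modelled on a solution of cohomogeneity one, which comes from an ordinary differential equation. When two components of the branch locus cross, the model has cohomogeneity two and one has to solve a nonlinear elliptic system. The cone angles are at least $4\pi$, so the solution is not a small perturbation of hyperbolic space. There is also no K\"ahler structure to reduce the system to a scalar equation. This article solves the problem in high dimensions.

\subsection{Statement of the results}

Let $\Sigma_1,\Sigma_2$ be transverse codimension-two submanifolds of a manifold $M$. A finite cover $X\to M$, branched along $\Sigma_1\cup\Sigma_2$, has \emph{type $(l_1,l_2)$} if it is everywhere locally modelled on $(x,z_1,z_2)\mapsto(x,z_1^{l_1},z_2^{l_2})$, with $\Sigma_i=\{z_i=0\}$. We first describe the hyperbolic manifolds we use.

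\begin{proposition}\label{sequence}
Let $n\geq6$. There are compact hyperbolic manifolds $M_0$ and $S$, of dimensions $n$ and $n-4$, and a constant $C$ with the following property. For all large $R$ there is a finite cover $M_R\to M_0$ containing connected, embedded, totally geodesic submanifolds $\Sigma_1,\Sigma_2$ of codimension two such that:
\begin{enumerate}
\item $\Sigma_1$ and $\Sigma_2$ have orthogonal normal planes where they meet, and $\Sigma_1\cap\Sigma_2$ is a copy of $S$.
\item Two distinct lifts of $\Sigma_1$ or $\Sigma_2$ to $\H^n$ either cross or are at distance at least $2R$.
\item $\vol(\Sigma_i)\leq Ce^{(n-3)R}$.
\item For all $l_1,l_2\geq2$, $M_R$ has a Galois cover of type $(l_1,l_2)$.
\end{enumerate}
\end{proposition}

\begin{theorem}\label{main}
For each $L\geq2$ there is an $n_0$ for which the following holds. Let $n\geq n_0$, let $2\leq l_1,l_2\leq L$, and let $(M_R)$ be any family as in Proposition~\ref{sequence}. When $R$ is sufficiently large, every cover of $M_R$ of type $(l_1,l_2)$ carries an Einstein metric which has negative sectional curvature and is not locally homogeneous.
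\end{theorem}

Near the crossing, these metrics approach the following model as $R\to\infty$.

\begin{theorem}\label{model}
For $n,l_1,l_2$ as above, $\H^{n-4}\times\R^2\times\R^2$ carries a complete metric with $\Ric=-(n-1)g$ and $\sec\leq-1/(8L^2)$, invariant under $\mathrm{Isom}(\H^{n-4})\times\mathrm O(2)\times\mathrm O(2)$. Along $\H^{n-4}\times\{0\}\times\{0\}$, the $i$-th factor $\R^2$ has sectional curvature $-(1-1/l_i)n+O(1)$.
\end{theorem}

The curvature operator of this metric has two eigenvalues of order $-n$, where that of the Fine--Premoselli model has one. So the local geometry differs from that of the examples in \cite{FP,HJ}.

These results fall short of the two main problems in the subject. Both are posed in \cite{HJ} (see also \cite{Ham}): is every Gromov--Thurston manifold Einstein, and is a compact hyperbolic manifold of dimension at least five Einstein in only one way? We settle neither. We treat only double crossings, and $n_0$ depends on $L$ and is not computed. We also make no claim about whether our covers admit hyperbolic metrics.

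\subsection{Brief outline of the proof}

The small parameter in Theorem~\ref{model} is $1/n$. After magnification by $\sqrt n$, a normal slice of the Fine--Premoselli model converges as $n\to\infty$ to the two-dimensional expanding Ricci soliton of \cite{GHMS}. A product of solitons is a soliton, so the crossing should look like the product of two such slices. The link between solitons and Einstein warped products with high-dimensional fibre is well known \cite{Case,ES}, and we use it only as a guide.

The product has flat planes, so this picture is too rough to give negative curvature. In \S\ref{approx} we refine it. The Fine--Premoselli model is exactly a spacelike hypersurface in the product of Minkowski space and a surface. With two surfaces in place of one, we get a hypersurface which is uniformly negatively curved and fails to be Einstein by only $O(1/n)$. In \S\ref{IFT} we prove a perturbation result with dimension-free constants, based on Koiso's inequality \cite{Koiso}. In \S\ref{proofs} we apply it twice: once to correct the model, and once on the compact manifolds.

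The second application follows \cite{FP,HJ}, with one difference. In \cite{HJ} the branch locus stays fixed while its collar widens. Here $\Sigma_2$ runs through the collar of $\Sigma_1$, so its volume must grow at least like $e^{(n-3)R}$. The gluing needs growth slower than $e^{(n-1)R}$. In \S\ref{arith} we use special cube complexes to attain the minimal rate.

\section{Gromov--Thurston manifolds with a crossing}\label{arith}

\subsection{The arithmetic lattice}

Realise $\H^n$ as a hyperboloid for the form $-\sqrt2x_0^2+x_1^2+\dots+x_n^2$. Its isometries with entries in $\Z[\sqrt2]$ form a cocompact lattice. We use four published facts.
\begin{enumerate}
\item[(F1)] A finite-index subgroup $\Gamma_0$ is the fundamental group of a compact cube complex $K$ which has a local isometry to a Salvetti complex \cite{HW2}.
\item[(F2)] In such a group, every quasiconvex subgroup is separable and is a retract of a finite-index subgroup \cite{HW1,BHW}.
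\item[(F3)] A compact connected cube complex with $v$ vertices and a local isometry to a Salvetti complex embeds in a cover of degree $v$ of that complex. This is the canonical completion of \cite{HW1}; its degree is exploited in \cite{BHP}.
\item[(F4)] The cubical convex hull of a $c$-quasiconvex set of vertices of $\widetilde K$ lies in a neighbourhood of that set whose radius depends only on $c$ and $K$ \cite{Hag}.
\end{enumerate}
We may assume that $\Gamma_0$ preserves orientation and is trivial modulo $3$. Put $M_0=\H^n/\Gamma_0$ and
\[
H=\{x_1=0\},\quad P_1=\{x_1=x_2=0\},\quad P_2=\{x_3=x_4=0\},\quad Q=P_1\cap P_2 .
\]
The stabiliser in $\Gamma_0$ of each of these subspaces acts cocompactly on it. It acts trivially on the normal coordinates, since an orthogonal matrix over $\Z[\sqrt2]$ is a signed permutation and so is the identity if it is trivial modulo $3$. In particular the stabiliser $\Lambda$ of $Q$ preserves $P_1$ and $P_2$. Put $S=Q/\Lambda$ and fix $o\in Q$.

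\subsection{The volume estimate}

\begin{lemma}\label{efficient}
For $i=1,2$ and $R\geq1$, the stabiliser of $P_i$ has a subgroup $\Gamma_i\supset\Lambda$ of index at most $Ce^{(n-3)R}$ such that $d(Q,\gamma Q)\geq2R$ for all $\gamma\in\Gamma_i\setminus\Lambda$. The constant $C$ is independent of $R$.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the $R$-neighbourhood of $Q$ in $P_i$, and let
\[
\mathcal A=\{\gamma\in\Gamma_0: d(\gamma o,\mathcal N)\leq\operatorname{diam}M_0\}.
\]
Fix a vertex $v$ of $\widetilde K$. Since $\mathcal N$ is convex, $\mathcal Av$ is quasiconvex with a constant independent of $R$. By (F4), its convex hull $\widetilde J$ stays within a distance of it which is independent of $R$. Modulo $\Lambda$, a neighbourhood of $\mathcal N$ in $\H^n$ of fixed radius $D$ has volume at most
\[
C\int_0^{R+D}\cosh^{n-4}t\,\sinh t\,\dd t\leq C'e^{(n-3)R}.
\]
Counting orbit points, we find that $J=\widetilde J/\Lambda$ has $O(e^{(n-3)R})$ vertices.

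Apply (F3) to $J$ and pull the resulting cover back to $K$. This gives $\Gamma'\leq\Gamma_0$, containing $\Lambda$ and of index $O(e^{(n-3)R})$, such that $J$ embeds in $\widetilde K/\Gamma'$. For $\gamma\in\Gamma'\setminus\Lambda$ we therefore have $\gamma\mathcal A\cap\mathcal A=\emptyset$, and hence $\gamma\mathcal N\cap\mathcal N=\emptyset$. Take $\Gamma_i$ to be the stabiliser of $P_i$ in $\Gamma'$.
\end{proof}

\subsection{Proof of Proposition~\ref{sequence}}

We combine $\Gamma_1$ and $\Gamma_2$ by a standard argument (compare \cite{BC}). The vertices of the Bass--Serre tree of $\Gamma_1*_\Lambda\Gamma_2$ determine translates of $P_1$ and $P_2$, and its edges determine translates of $Q$. A reduced path of length $m\geq2$ gives subspaces $P^0,\dots,P^m$, with $Q^k=P^{k-1}\cap P^k$. For $0<k<m$, let $c_k\subset P^k$ be the common perpendicular of $Q^k$ and $Q^{k+1}$. It has length $2R_k\geq2R$. Let $H_k\subset\H^n$ be its perpendicular bisector.

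Suppose $c_k$ and $c_{k+1}$ leave $Q^{k+1}$ at $p$ and $p'$, in the unit directions $e$ and $e'$. In Minkowski space, $e$ is orthogonal to the span of $P^{k+1}$ and $e'$ to the span of $P^k$. The unit normals of $H_k$ and $H_{k+1}$ which point away from $Q^{k+1}$ are
\[
\nu=\sinh R_k\,p+\cosh R_k\,e,\qquad \nu'=\sinh R_{k+1}\,p'+\cosh R_{k+1}\,e' .
\]
For large $R$ we have $\langle\nu,\nu'\rangle<-1$. So the half-spaces which they point into are disjoint, and
\begin{equation}\label{walls}
\cosh d(H_k,H_{k+1})=\sinh R_k\sinh R_{k+1}\cosh d(p,p').
\end{equation}
Moreover, for $z\in P^{k+1}$,
\begin{equation}\label{wall-plane}
\langle z,\nu\rangle=-\sinh R_k\cosh d(z,p)\leq-\sinh R,
\end{equation}
and the same holds at the other end of $c_k$. So the $H_k$ are nested and separate $P^0$ from $P^m$, and $d(P^0,P^m)\geq2R$.

Let $\Delta=\langle\Gamma_1,\Gamma_2\rangle$ and $\mathcal P=\Delta(P_1\cup P_2)$. The group $\Delta$ acts properly and cocompactly on $\mathcal P$. Join $o$ to $\gamma o$ inside $\mathcal P$ by the perpendiculars $c_k$ and by segments in the $Q^k$. By \eqref{walls} and \eqref{wall-plane}, this path has length at most $2d(o,\gamma o)$ when $R$ is large. Hence $\Delta$ is quasiconvex.

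Only finitely many double cosets $\Delta\gamma\Delta$ in $\Gamma_0$ have $d(\gamma\mathcal P,\mathcal P)<2R$. By (F2) there is a finite-index subgroup $\Gamma\supset\Delta$ which avoids all of them except $\Delta$ itself. Put $M_R=\H^n/\Gamma$ and $\Sigma_i=P_i/\Gamma_i$. Parts 1 and 2 follow from the above, and part 3 from Lemma~\ref{efficient}.

For part 4 we use a retraction, as in \cite{HJ}. Let $\Gamma_H$ be the stabiliser of $H$ in $\Gamma$. The submanifold $\Sigma_1$ is a two-sided hypersurface of $H/\Gamma_H$, and intersection with it defines a homomorphism $\Gamma_H\to\Z/2$. By (F2) this extends to a finite-index subgroup of $\Gamma$. Let $M'\to M_R$ be the cover given by the kernel of the extension. In $M'$, one or two components of the preimage of $\Sigma_1$ together bound an oriented immersed hypersurface. So $M'$ has a cyclic cover of degree $l_1$ branched along them.

The monodromy of the composite cover is a homomorphism $\mu_1$ from $\pi_1(M_R\setminus\Sigma_1)$ to a finite group, which sends the meridian to an element of order $l_1$. Define $\mu_2$ in the same way. The kernel of $(\mu_1,\mu_2)$ on $\pi_1(M_R\setminus(\Sigma_1\cup\Sigma_2))$ defines a Galois cover of type $(l_1,l_2)$. \qed

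\section{The approximate solution}\label{approx}

In this section $1\leq l_i\leq L$ and $n$ is large in terms of $L$. Constants depend on $L$ but never on $n$. Pointwise norms of tensors are Hilbert--Schmidt norms.

\subsection{The Fine--Premoselli model as a hypersurface}

Given $l$, let $u_0\leq1$ be the positive root of $(n-1)u^2-2u/l=n-3$. For $u\geq u_0$ put
\[
V=u^2-1+au^{3-n},\qquad a=(1-u_0^2)u_0^{n-3}.
\]
Then $V(u_0)=0$ and $V'(u_0)=2/l$, and $0<V'\leq2u$. With $\theta\in\R/2\pi l\Z$, the formulas
\[
\tau=\frac{\dd u^2}{V}+V\dd\theta^2,\qquad \sigma=\tau+\dd u^2
\]
define smooth metrics on a surface $Z\cong\R^2$, on which $u$ is a smooth function. The model of \cite{FP} is $\tau+u^2g_{\H^{n-2}}$. This is the metric induced on the future sheet of $\{\langle\xi,\xi\rangle=-u^2\}$ in $\R^{n-2,1}\times(Z,\sigma)$.

Define the following functions of $u$:
\[
w=\frac{u^2}{1+V},\quad \epsilon=1-w,\quad r=\frac{n-1}2\,\epsilon,\quad t^2=\frac V{1+V},\quad \kappa=r(n-2-r).
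\]
One checks that $w'=2rw/u$, that $uV'=2(1-r)(1+V)$, and that $\kappa=r\big((n-1)w-(1-r)\big)$. The function $r$ is non-increasing, so $0\leq r\leq r(u_0)=1-u_0/l$.

\begin{lemma}\label{surface}
On $(Z,\sigma)$ the function $f=u^2/2$ satisfies $|\nabla f|^2=u^2t^2=u^2-w$ and $\Hess f=\sigma-r\tau$. The Gauss curvature is $-\kappa/u^2$.
\end{lemma}

\begin{proof}
The unit radial vector is $t\,\partial_u$, which gives the first formula. The radial eigenvalue of $\Hess f$ is $(u^2-w)'/2u=1-r/(1+V)$. The angular eigenvalue is $ut^2V'/2V=1-r$. Finally $t\,\partial_u\sqrt V=(1-r)/\sqrt w$, so the curvature is $-(1+V)^{-1/2}\big((1-r)/\sqrt w\big)'=-\kappa/u^2$.
\end{proof}

The natural variable for large $n$ is $s=n(u-u_0)\geq0$. Put $\rho=(1+s/n)^{-n}$. For any fixed $k$, $\rho(1+s)^k$ is bounded independently of $n\geq k$. From $w=(1+au^{1-n})^{-1}$ and $1-u_0^2\leq2/(n-1)$ we obtain, for each $k\geq0$,
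\begin{equation}\label{sizes}
|\partial_s^kr|\leq C_k\,\rho\,(1+s),\qquad nV+|\partial_s^k(nt^2)|\leq C_k(1+s)^2 .
\end{equation}

\subsection{The metric near a crossing}

Let $Z_1,Z_2$ be the surfaces for $l_1,l_2$. A subscript $i$ marks a quantity on $Z_i$, and $j$ always denotes the other index. Put $U^2=u_1^2+u_2^2-1$ and
\[
Y=\big\{(\xi,p_1,p_2)\in\R^{n-4,1}\times Z_1\times Z_2:\ \langle\xi,\xi\rangle=-U^2,\ \xi\text{ future pointing}\big\}.
\]
The ambient space carries the product of the Minkowski metric with $\sigma_1$ and $\sigma_2$. Write $B=Z_1\times Z_2$. Then $Y\cong\H^{n-4}\times B$, and the induced metric is
\begin{equation}\label{ansatz}
g=(\sigma_1+\sigma_2-\dd U^2)+U^2g_{\H^{n-4}} .
\end{equation}
When $l_2=1$, $Z_2$ is the Euclidean plane and $g$ is the Fine--Premoselli model. Put $E=\Ric(g)+(n-1)g$.

\begin{proposition}\label{approx-prop}
For large $n$, $g$ is a complete Riemannian metric with $\sec\leq-1/(4L^2)$. For $k\leq10$ the rescaled metric $\hat g=ng$ satisfies
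\[
|\nabla^k\Rm(\hat g)|_{\hat g}\leq C,\qquad |\nabla^kE|_{\hat g}\leq Cn^{-2},\qquad
\int_B|\nabla^kE|^2_{\hat g}\,U^{n-4}\,\dd\!\vol_{\hat g|_B}\leq Cn^{-4}.
\]
\end{proposition}

The proof takes up the rest of this section. The hypersurface $Y$ is a level set of $F=\frac12\langle\xi,\xi\rangle+f_1+f_2$. By Lemma~\ref{surface},
\[
\langle\nabla F,\nabla F\rangle=-N^2,\qquad N^2=1-\epsilon_1-\epsilon_2=1-O(1/n).
\]
So $Y$ is spacelike. Write $(T\wedge T)_{abcd}=T_{ac}T_{bd}-T_{ad}T_{bc}$. The second fundamental form is $\Hess F/N$, and $\sigma\wedge\sigma=(1+V)\,\tau\wedge\tau$. The Gauss equation then gives
\begin{equation}\label{gauss}
\II=\frac{g-P}{N},\quad P=r_1\tau_1+r_2\tau_2,\qquad
\Rm=-\sum_i\frac{\kappa_i}{w_i}\,\tau_i\wedge\tau_i-\II\wedge\II .
\end{equation}

Away from the axes write $\tau_i=\alpha_i^2+\beta_i^2$, where $\alpha_i=\dd u_i/\sqrt{V_i}$ and $\beta_i=\sqrt{V_i}\,\dd\theta_i$. The $g$-inner product of two ambient covectors $\alpha,\alpha'$ is $\langle\alpha,\alpha'\rangle+\alpha(\nabla F)\alpha'(\nabla F)/N^2$. We have $\langle\alpha_i,\alpha_i\rangle=1-t_i^2$ and $\alpha_i(\nabla F)=\sqrt{w_i}\,t_i$. So the $\beta_i$ are orthonormal and orthogonal to both $\alpha_1$ and $\alpha_2$, while
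\begin{equation}\label{gram}
|\alpha_i|_g^2=1+\frac{\epsilon_jt_i^2}{N^2},\qquad g(\alpha_1,\alpha_2)=\frac{\sqrt{w_1w_2}\,t_1t_2}{N^2}.
\end{equation}
In particular $|\dd u_i|\leq Cu_i$, so $g$ is complete.

By \eqref{sizes}, $r_it_i^2=O(1/n)$. Hence \eqref{gram} shows that the largest eigenvalue of $P$ is at most $\max r_i+O(1/n)\leq1-1/L+O(1/n)$. Thus $\II\geq g/(2L)$ for large $n$. Since $\kappa_i\geq0$, \eqref{gauss} gives $\sec\leq-1/(4L^2)$.

\begin{lemma}\label{error}
Put
\[
\delta_i=\frac{r_i\epsilon_jt_i^2}{N^2},\qquad
A_i=-r_i\Big(\frac{(1-r_i)\epsilon_j}{w_i}+\delta_j\Big),\qquad
D_i=\epsilon_j\Big(\frac{\kappa_i}{w_i}+\frac{r_i^2}{N^2}\Big).
\]
Then
\begin{multline*}
N^2E=(\delta_1+\delta_2)g+\sum_i\Big((A_i-t_i^2D_i)\tau_i+w_iD_i\frac{\dd u_i^2}{u_i^2}\Big)\\
+\frac{r_1r_2w_1w_2}{N^2u_1u_2}(\dd u_1\otimes\dd u_2+\dd u_2\otimes\dd u_1).
\end{multline*}
\end{lemma}

\begin{proof}
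The Ricci contraction of $T\wedge T$ is $(\tr T)T-T^2$. By \eqref{gram}, $\tr P=\sum_i(2r_i+\delta_i)$. Recall also that $2r_i=(n-1)\epsilon_i$. So \eqref{gauss} gives
\[
N^2E=(\delta_1+\delta_2)g+(n-2-\tr P)P+P^2-\sum_i\frac{\kappa_iN^2}{w_i}\big(\alpha_i^2+|\alpha_i|^2\beta_i^2\big).
\]
Leave the first term aside and use $N^2=w_i-\epsilon_j$. The coefficient of $\alpha_i^2$ is
\[
r_i(n-2-r_i-2r_j-\delta_j)-\kappa_i+\frac{\kappa_i\epsilon_j}{w_i}
=\frac{\kappa_i\epsilon_j}{w_i}-r_i(2r_j+\delta_j).
\]
This equals $A_i$, because $\kappa_i\epsilon_j/w_i=2r_ir_j-r_i(1-r_i)\epsilon_j/w_i$. The cancellation of $2r_ir_j$ here is what makes $E$ small. The coefficient of $\beta_i^2$ is
\[
\frac{\kappa_i\epsilon_j(1-t_i^2)}{w_i}-r_i(2r_j+\delta_1+\delta_2)=A_i-t_i^2D_i .
\]
The remaining part of $P^2$ is $r_1r_2\,g(\alpha_1,\alpha_2)(\alpha_1\otimes\alpha_2+\alpha_2\otimes\alpha_1)$. Substituting $t_i\alpha_i=\sqrt{w_i}\,\dd u_i/u_i$ gives the formula, which extends over the axes by continuity.
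\end{proof}

\subsection{Estimates on derivatives}

For a symmetric 2-tensor $T$ and a 1-form $\omega$, write $(T\odot\omega)_{abc}=T_{ab}\omega_c+T_{ac}\omega_b$. The covariant derivative on $Y$ of a restricted ambient tensor is its ambient derivative, plus one term for each slot in which $\II\otimes\nabla F/N$ is inserted. Applying this to $\dd f_i$ and to the parallel tensor $\sigma_i$ gives
\begin{equation}\label{closed-system}
\nabla\dd u_i=\frac{1-r_i}{u_i}\,\tau_i+\frac{u_it_i^2}{N}\,\II,\qquad
\nabla\tau_i=\Big(\frac{w_i}N\,\II-(1-r_i)\tau_i\Big)\odot\frac{\dd u_i}{u_i}.
\end{equation}

We keep track of sizes as follows. Let $I\subset\{1,2\}$. A function $\varphi(s_1,s_2)$, which may depend on $n$, has \emph{class $I$} if for each multi-index $\mu$ there is a $C$ such that for all large $n$,
\[
|\partial^\mu\varphi|\leq C\prod_{i\in I\text{ or }\mu_i>0}\rho_i(1+s_i)^C .
\]
By \eqref{sizes}, $r_i$ has class $\{i\}$, while $N^{-1}$ and $w_i^{\pm1}$ have class $\emptyset$. A product of functions of classes $I$ and $I'$ has class $I\cup I'$. If $i\in I$, multiplication by $u_i^{\pm1}$ or by $nt_i^2$ preserves class $I$.

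Put $\hat\tau_i=n\tau_i$. Consider terms which, up to the order of the slots, are a function $\varphi$ times a tensor product of copies of $\hat g/\sqrt n$, $\hat\tau_i$ and $\dd s_i$. Call such a term \emph{admissible for $I$} if $\varphi$ has a class which contains $I$ and contains each $i$ for which $\hat\tau_i$ or $\dd s_i$ occurs. A tensor has \emph{class $I$} if it is a sum of boundedly many admissible terms. With respect to $\hat g$ we have $|\hat g/\sqrt n|=1$, $|\hat\tau_i|\leq C$ and $|\dd s_i|^2\leq CnV_i\leq C(1+s_i)^2$. So a tensor $T$ of class $I$ satisfies
\begin{equation}\label{class-bound}
|T|_{\hat g}\leq C\prod_{i\in I}\rho_i(1+s_i)^C .
\end{equation}

By \eqref{gauss}, $\sqrt n\,\II$ has class $\emptyset$. Multiplying \eqref{closed-system} by $n$ gives
\[
\nabla\dd s_i=\frac{1-r_i}{u_i}\,\hat\tau_i+\frac{u_i\,nt_i^2}{N}\,\II,\qquad
\nabla\hat\tau_i=\Big(\frac{w_i}N\,\II-\frac{1-r_i}n\,\hat\tau_i\Big)\odot\frac{\dd s_i}{u_i}.
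\]
Hence $\nabla$ preserves each class. Now
\[
\Rm(\hat g)=-\sum_i\frac{\kappa_i}{nw_i}\,\hat\tau_i\wedge\hat\tau_i-(\sqrt n\,\II)\wedge(\sqrt n\,\II)
\]
has class $\emptyset$. The functions $n^2\delta_i$, $nA_i$ and $D_i$ have class $\{1,2\}$. So, by Lemma~\ref{error}, the tensor $n^2E$ has class $\{1,2\}$. With \eqref{class-bound}, this proves the pointwise bounds in Proposition~\ref{approx-prop}.

For the integral bound, put $\bar u_i=1+s_i/n\geq\max(u_i,1)$. Then $U^2\leq\bar u_1^2+\bar u_2^2-1\leq\bar u_1^2\bar u_2^2$, so $U^{n-4}\leq(\rho_1\rho_2)^{-1}$. By \eqref{ansatz}, the volume form of $\hat g|_B$ is at most that of $n\sigma_1+n\sigma_2$, which is $\prod_i\sqrt{1+V_i}\,\dd s_i\,\dd\theta_i$. The integral is therefore at most
\[
Cn^{-4}\prod_i\int_0^\infty\rho_i(1+s_i)^C\dd s_i\leq Cn^{-4}.
\]
This completes the proof of Proposition~\ref{approx-prop}. \qed

\section{The inverse function theorem}\label{IFT}

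\subsection{A statement which is uniform in the dimension}

Let $(X,g)$ be a complete Riemannian manifold of dimension $n\geq4$. Let $G$ be a closed group of isometries, $\Pi\leq G$ a cocompact lattice, and $v>0$. For $G$-invariant tensors put
\[
\|T\|_m^2=\frac1v\sum_{k\leq m}\int_{X/\Pi}|\nabla^kT|^2 .
\]

\begin{proposition}\label{perturb}
Given $m\geq6$ and $A\geq1$, there are $\eta,C>0$, depending only on $m$ and $A$, with the following property. Let $0<\lambda\leq A$ and $E=\Ric+\lambda g$. Suppose that
\begin{enumerate}
\item $\sec\leq-1/(An)$;
\item $|\nabla^k\Rm|+|\nabla^kE|\leq A$ for $k\leq m$;
\item $\sup|T|\leq A\|T\|_3$ for all $G$-invariant tensors $T$;
\item $\|E\|_m\leq\eta/n$.
\end{enumerate}
Then there is a smooth $G$-invariant tensor $h$ with $\|h\|_{m+2}\leq C\|E\|_m$ such that $g'=g+h$ is negatively curved and $\Ric(g')=-\lambda g'$. On each plane, the sectional curvatures of $g$ and $g'$ differ by at most $C\|E\|_m$.
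\end{proposition}

In this section constants depend only on $m$ and $A$. The dimension could enter through a trace, since $|\tr T|$ can be as large as $\sqrt n\,|T|$. We write $T*T'$ for a sum of boundedly many contractions, each of which pairs slots of $T$ only with slots of $T'$. By Cauchy--Schwarz, $|T*T'|\leq C|T||T'|$. In each term of the Leibniz rule for $\nabla^k(T*T')$ with $k\leq m$, one factor carries at most $m-3$ derivatives. So hypothesis 3 gives
\begin{equation}\label{algebra}
\|T*T'\|_m\leq C\|T\|_m\|T'\|_m .
\end{equation}

\subsection{The linearisation is invertible}

Put $(\mathring Rh)_{ab}=R_{apbq}h^{pq}$ and $\mathcal Lh=\nabla^*\nabla h-2\mathring Rh$.

\begin{lemma}\label{linear}
For each invariant symmetric 2-tensor $\psi$ with $\|\psi\|_m<\infty$, there is a unique invariant $h\in L^2$ with $\mathcal Lh=\psi$. It satisfies $\|h\|_{m+2}\leq C\|\psi\|_m$.
\end{lemma}

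\begin{proof}
We begin with Koiso's argument \cite{Koiso}. The Weitzenb\"ock formula for $h$, viewed as a $T^*X$-valued 1-form, gives
\[
\int|\nabla h|^2\geq\int\langle\mathring Rh-\Ric\circ h,h\rangle .
\]
At a point, let $h_a$ be the eigenvalues of $h$, and let $K_{ab}$ be the sectional curvatures of the planes spanned by an eigenbasis. Then
\[
\int\langle\mathcal Lh,h\rangle\geq-\int\sum_{a<b}K_{ab}(h_a+h_b)^2\geq\frac{n-2}{An}\int|h|^2\geq\frac1{2A}\int|h|^2 .
\]
Since $|\mathring Rh|\leq A|h|$, the quadratic form also controls $\|h\|_1^2$. By the Lax--Milgram theorem and completeness, there is a unique $L^2$ solution on $X/\Pi$, and $\|h\|_1\leq C\|\psi\|_0$. Its average over $\Pi\backslash G$ is another solution, so it is $G$-invariant.

For any tensor $T$,
\[
[\nabla^*\nabla,\nabla]T=\pm\lambda\nabla T+E*\nabla T+\Rm*\nabla T+\nabla E*T .
\]
Here the second Bianchi identity has been used to write the divergence of $\Rm$ in terms of $\nabla E$. Integration by parts, justified by completeness, gives $\|\nabla^2T\|_0^2\leq\|\nabla^*\nabla T\|_0^2+C\|T\|_1^2$. Take $T=\nabla^kh$ and commute $k$ more times. For $k\leq m$ we get
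\[
\|h\|_{k+2}\leq C\big(\|\nabla^*\nabla h\|_k+\|h\|_{k+1}\big)\leq C\big(\|\psi\|_k+\|h\|_{k+1}\big).
\]
The estimate follows by induction on $k$.
\end{proof}

\subsection{Proof of Proposition~\ref{perturb}}

Let $\zeta^c=g'^{ab}(\Gamma'^c_{ab}-\Gamma^c_{ab})$ be DeTurck's vector field, and put
\[
\Phi(h)=2\Ric(g')+2\lambda g'-\mathrm{Lie}_\zeta\,g' .
\]
We use this gauge because no traces of $h$ appear in it. By Shi's formula \cite[Lemma 2.1]{Shi},
\begin{align*}
\Phi(h)_{ij}={}&-g'^{ab}\nabla_a\nabla_bh_{ij}+g'^{ab}g^{pq}\big(g'_{ip}R_{jaqb}+g'_{jp}R_{iaqb}\big)+2\lambda g'_{ij}\\
&-\tfrac12g'^{ab}g'^{pq}\big(\nabla_ih_{pa}\nabla_jh_{qb}+2\nabla_ah_{jp}\nabla_qh_{ib}-2\nabla_ah_{jp}\nabla_bh_{iq}\\
&\hspace{3cm}-2\nabla_jh_{pa}\nabla_bh_{iq}-2\nabla_ih_{pa}\nabla_bh_{jq}\big).
\end{align*}
Write $g'^{-1}=g^{-1}+k$, where $k=-h+h^2-\cdots$. By \eqref{algebra} this series converges in $\|\cdot\|_m$ when $\|h\|_m$ is small. Then
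\[
\Phi(h)=2E+\mathcal Lh+E\circ h+h\circ E+\mathcal Q(h).
\]
Here $\mathcal Q(h)$ is a sum of terms $k*\nabla^2h$, $\Rm*(k+h)$, $h*(\Rm*k)$ and $\nabla h*\nabla h$, the last with up to two further factors of $k$. By \eqref{algebra}, on a small ball,
\[
\|\mathcal Q(h)-\mathcal Q(\tilde h)\|_m\leq C\big(\|h\|_{m+2}+\|\tilde h\|_{m+2}\big)\|h-\tilde h\|_{m+2}.
\]
For small $\eta$, Lemma~\ref{linear} and the contraction mapping theorem now give an invariant zero $h$ of $\Phi$ with $\|h\|_{m+2}\leq C\|E\|_m$. It is smooth by elliptic regularity.

By hypothesis 3, $h$ and its first two derivatives are bounded pointwise by $C\|E\|_m$. The difference $\Rm(g')-\Rm(g)$ is a sum of terms $\nabla^2h$, $h*\Rm$ and $\nabla h*\nabla h$, the last possibly with a factor of $k$. So sectional curvatures change by at most $C\|E\|_m\leq C\eta/n$, and they stay negative if $\eta$ is small.

Finally, apply the Bianchi operator of $g'$ to the equation $\Phi(h)=0$. This gives $\nabla'^*\nabla'\zeta=\Ric(g')\zeta$. The field $\zeta$ lies in $L^2(X/\Pi)$, the metric $g'$ is complete, and $\Ric(g')<0$. So integration by parts gives $\zeta=0$, and $g'$ is Einstein. \qed

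\section{Proving the theorems}\label{proofs}

\subsection{Proof of Theorem~\ref{model}}

We apply Proposition~\ref{perturb} to $(Y,\hat g)$ with $m=10$, $\lambda=(n-1)/n$ and
\[
G=\mathrm{Isom}(\H^{n-4})\times\mathrm O(2)\times\mathrm O(2).
\]
Let $\Pi$ be any torsion-free cocompact lattice in the first factor. Choose $v$ so that $\|T\|_0^2=\int_B|T|^2U^{n-4}\,\dd\!\vol_{\hat g|_B}$. Proposition~\ref{approx-prop} gives hypotheses 1 and 2, with $A$ depending only on $L$. It also gives $\|E\|_{10}\leq Cn^{-2}$, and hence hypothesis 4 for large $n$.

It remains to check hypothesis 3. Since $U^2\geq1-4/(n-1)$, the weight $U^{n-4}$ is bounded below independently of $n$. The slice $B\subset Y$ is totally geodesic. So it is a complete, simply connected four-manifold whose curvature is negative and uniformly bounded. On its unit balls, the embeddings $W^{1,2}\subset L^4$, $W^{1,4}\subset L^8$ and $W^{1,8}\subset L^\infty$ therefore hold with uniform constants. If $T$ is invariant then the functions $|\nabla^kT|$ descend to $B$, and $|\dd|\nabla^kT||\leq|\nabla^{k+1}T|$. Applying the three embeddings to $|\nabla^2T|$, $|\nabla T|$ and $|T|$ in turn gives hypothesis 3.

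Scaling back, we obtain a $G$-invariant metric
\[
g_Y=g+h,\qquad \Ric(g_Y)=-(n-1)g_Y,\qquad \|h\|_{12}<\infty .
\]
Its sectional curvatures differ from those of $g$ by $O(1/n)$, so they are at most $-1/(8L^2)$ for large $n$. Where both $u_i$ are minimal, $r_i=1-1/l_i+O(1/n)$. There \eqref{gauss} shows that the plane tangent to $Z_i$ has curvature $-(1-1/l_i)n+O(1)$. \qed

\subsection{The interpolated metrics}

From now on $n\geq n_0$ is fixed. Constants may depend on $n$, but not on $R$. Let $X\to M_R$ be a Galois cover of type $(l_1,l_2)$, with group $G_R$. Put $b=\cosh R$. Fix a smooth function $\chi\colon\R\to[0,1]$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$.

Let $\mathcal C_l$ be the flat cone of angle $2\pi l$. The cover of $\H^n$ branched along two crossing subspaces is
\[
\widehat\H=\big\{(\xi,z_1,z_2)\in\R^{n-4,1}\times\mathcal C_{l_1}\times\mathcal C_{l_2}:\ \langle\xi,\xi\rangle+|z_1|^2+|z_2|^2=-1\big\},
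\]
with $\xi$ future pointing. We identify it with $Y$ as follows. On each $Z_i$ put $e=(1-u_0^2)\chi(u)$. Let $\iota_i\colon Z_i\to\mathcal C_{l_i}$ be the map which preserves $\theta$ and has $|\iota_i|^2=u_i^2-1+e_i$. Define
\[
\Psi(\xi,p_1,p_2)=(1-e_1-e_2)^{-1/2}\big(\xi,\iota_1(p_1),\iota_2(p_2)\big).
\]
The $e_i$ and their first derivatives are $O(1/n)$ and vanish for $u_i\geq2$. So, for $n_0$ large, the induced map of quadrants $(u_1^2,u_2^2)\mapsto(|z_1|^2,|z_2|^2)$ has positive Jacobian. It is proper and takes each side to the corresponding side. Hence $\Psi\colon Y\to\widehat\H$ is a $G$-equivariant diffeomorphism.

Let $g^b$ be the metric on $Y$ obtained by replacing each $V$ in $\sigma$ by
\[
\widetilde V=u^2-1+au^{3-n}\chi(4u/b).
\]
Then
\begin{equation}\label{cutoff}
g^b-g=\sum_i\Big(\frac{V_i}{\widetilde V_i}-1\Big)\alpha_i^2+\Big(\frac{\widetilde V_i}{V_i}-1\Big)\beta_i^2 .
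\end{equation}
By \eqref{closed-system}, the tensors $\tau_i$ and $\dd u_i/u_i$ are bounded with all their derivatives. So $g^b-g=O(b^{1-n})$ with all derivatives. The functions $\chi(8U/b)$ likewise have uniformly bounded derivatives. Hence $h^b=\chi(8U/b)h$ tends to $h$ in $\|\cdot\|_{12}$ as $b\to\infty$, and so also in $C^9$. It is supported in
\[
\mathcal O=\{u_1\leq b/2,\ u_2\leq b/2\}.
\]

Where $u_2\geq b/2$, the second surface is flat and $e_2=0$. There $\Psi_*g^b$ agrees locally with the metric given by the same recipe for the pair $(l_1,1)$. That metric is the interpolated metric of \cite{FP}. It is invariant under all the isometries which preserve the first branch locus, and it is hyperbolic where $u_1\geq b/2$. The same holds with the indices exchanged. Moreover, $\Psi$ maps $\{u_i\leq b/2\}$ into a tube about the $i$-th branch locus of radius less than $R$.

By part 2 of Proposition~\ref{sequence}, a point of $\H^n$ is at distance less than $R$ from at most two lifts of the branch locus. If there are two, then they cross. So the following prescriptions patch to give a smooth $G_R$-invariant metric $g_R$ on $X$:
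\begin{itemize}
\item near two lifts, use $\Psi_*(g^b+h^b)$;
\item near one lift, use the interpolated metric of \cite{FP};
\item elsewhere, use the hyperbolic metric.
\end{itemize}

\subsection{Proof of Theorem~\ref{main}}

We apply Proposition~\ref{perturb} to $(X,g_R)$ with $m=6$, $\lambda=n-1$, $G=\Pi=G_R$ and $v=1$. As $R\to\infty$, the metric $g_R$ is locally as $C^9$-close as we like to $g_Y$, to a Fine--Premoselli model, or to $\H^n$. This gives hypotheses 1 and 2, uniformly in $R$.

The metric $g_R$ is uniformly bi-Lipschitz to the pull-back of the hyperbolic metric. To see this, note that where $u_i\geq2$, replacing $V_i$ by $u_i^2-1$ changes the metric by a factor $1+O(1/n)$, by the formula in \eqref{cutoff}. What remains is compact modulo the symmetries of the relevant model.

The injectivity radius of $M_R$ is at least that of $M_0$. So there is a radius, independent of $R$, such that each ball of this radius in $X$ lies in a simply connected open set which maps at most $l_1l_2$-to-one to $M_R$. As $g_R$ is negatively curved, the injectivity radius of $X$ is also bounded below. The Sobolev inequality on these balls gives $\sup|T|\leq C\|T\|_d$, where $d=\lfloor n/2\rfloor+1$.

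This is hypothesis 3 with $d$ in place of $3$. The proof of Proposition~\ref{perturb} is unchanged by this substitution, provided $m\geq2d$, so we raise $m$ to $2d$. To do so we need more derivatives of $h$. For fixed $n$, the tensors $\Rm(g)$ and $E$ are bounded with all derivatives, by \eqref{closed-system}. By Lemma~\ref{error}, every derivative of $E$ is $O((u_1u_2)^{1-n})$, and so is square integrable on $Y/\Pi$. Interior elliptic estimates for $\Phi(h)=0$ on unit balls first bound all derivatives of $h$ uniformly. The corresponding $L^2$ estimates, summed over a cover of $Y/\Pi$ of bounded multiplicity, then give $\|h\|_k<\infty$ for every $k$. Hence $h^b\to h$ in every $\|\cdot\|_k$ and every $C^k$, and hypotheses 1 and 2 hold with $m=2d$.

It remains to show that $E_R=\Ric(g_R)+(n-1)g_R$ satisfies $\|E_R\|_m\to0$. On the part of $X$ modelled on $\mathcal O$ we have
\[
g_R-g_Y=(g^b-g)+(h^b-h),
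\]
and $g_Y$ is Einstein. So the first $m$ derivatives of $E_R$ are bounded pointwise by a constant times the first $m+2$ derivatives of this difference. By \eqref{ansatz}, this part of $X/G_R$ has volume at most $Cb^n\vol(S)$. Its contribution to $\|E_R\|_m^2$ is therefore at most
\[
C\vol(S)\big(b^{2-n}+\|h^b-h\|_{m+2}^2\big).
\]
This tends to zero, since $S$ does not depend on $R$.

On the rest of $X$, $E_R$ is $O(b^{1-n})$ with all derivatives, and it is supported in the shells $b/4\leq u_i\leq b/2$. In $X/G_R$ these have volume at most $Cb^{n-1}\vol(\Sigma_i)$. By part 3 of Proposition~\ref{sequence}, their contribution is at most
\[
Cb^{2-2n}\,b^{n-1}\,b^{n-3}=Cb^{-2}.
\]

So hypothesis 4 holds for large $R$. We obtain a $G_R$-invariant, negatively curved Einstein metric on $X$, whose sectional curvatures differ from those of $g_R$ by $o(1)$. They are all close to $-1$ in the hyperbolic region, whereas over $S$ some are close to $-(1-1/l_i)n+O(1)$. So the metric is not locally homogeneous. It descends to the orbifold $X/G_R$. Every cover of $M_R$ of type $(l_1,l_2)$ is an orbifold cover of $X/G_R$, and so inherits the metric. \qed

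\end{document}
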